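\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\A{\mathbb A}\def\C{\mathbb C}\def\Q{\mathbb Q}\def\Z{\mathbb Z}
\def\N{\mathbb N}\def\KK{\mathbb K}\def\p{\mathbb P}
\def\Qbar{\bar{\mathbb Q}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Unlikely intersections for H\'enon maps]{Unlikely intersections in algebraic families of H\'enon maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that two marked points in one-parameter algebraic families of H\'enon maps are simultaneously periodic for only finitely many parameters, unless one of them is always periodic or a conjugacy between iterates sends one to the other. The dynamical Manin--Mumford conjecture of Dujardin and Favre follows, together with its relative and Bogomolov versions.
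\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The purpose of this paper is to understand when marked points in algebraic families of H\'enon maps can be periodic for infinitely many parameters. For polynomials in one variable, problems of this kind were raised by Baker and DeMarco~\cite{BD1,BD2}. They motivated the analysis by Favre and Gauthier of the Green function near a degenerate parameter~\cite{FG1}, and led to the results of~\cite{FG3,JX}. We refer to~\cite{DM,GT,NZ} for recent work with more parameters or with endomorphisms in higher dimension. Here we treat polynomial automorphisms of the plane.

\medskip

We first fix the terminology. A polynomial automorphism $f$ of $\A^2$ is of \emph{H\'enon type} if its dynamical degree $d=\lim\deg(f^n)^{1/n}$ is larger than $1$. Let $S$ be an irreducible complex algebraic curve. A \emph{pair} $(f,a)$ over $S$ consists of an automorphism $f$ of H\'enon type defined over $\C(S)$ and of a point $a\in\C(S)^2$. It is \emph{periodic} if $f^n(a)=a$ for some $n\ge1$. For all but finitely many $t\in S$ it specializes to an automorphism $f_t$ of $\C^2$ and to a point $a(t)$. We write $\Per(f,a)$ for the set of these $t$ for which $a(t)$ is periodic under $f_t$.

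When $f_t$ and $z$ are defined over $\Qbar$, we set $\hat h^+_{f_t}(z):=\limsup d^{-n}h(f_t^n(z))$, where $h$ is the naive height. This is the forward canonical height of Kawaguchi~\cite{Kaw}.

\begin{maintheorem}
Let $(f,a)$ and $(g,b)$ be two non-periodic pairs over $S$. Assume that one of the following holds:
\begin{enumerate}
\item the set $\Per(f,a)\cap\Per(g,b)$ is infinite;
\item the curve and the pairs are defined over $\Qbar$, and $\hat h^+_{f_t}(a(t))+\hat h^+_{g_t}(b(t))$ tends to $0$ along a sequence of distinct points of $S(\Qbar)$.
\end{enumerate}
Then there exist integers $n,m\ge1$ and a polynomial automorphism $\sigma$ of the plane, defined over $\C(S)$, such that
\[\sigma\circ f^n=g^m\circ\sigma\quad\text{and}\quad\sigma(a)=b.\]
\end{maintheorem}

No assumption is made on the degrees or on the Jacobians, and the families may be constant. The conclusion implies that $\Per(f,a)$ and $\Per(g,b)$ agree up to a finite set. Heights in families of H\'enon maps were studied by Ingram~\cite{I} and by Hsia and Kawaguchi~\cite{HK}. For two marked points in one family, the latter used equidistribution to compare the sets of periodic parameters, and asked for a dynamical relation explaining their coincidence.

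\medskip

In the plane, periodicity imposes two equations, so that the problem is already meaningful for a single marked point. Taking $(g,b)=(f^{-1},a)$, we get a relative Manin--Mumford statement.

\begin{corollary}\label{cor1}
Let $(f,a)$ be a non-periodic pair such that $\Per(f,a)$ is infinite. Then there exist $n\ge1$ and a polynomial involution $\sigma$ defined over $\C(S)$ such that $\sigma\circ f^n\circ\sigma=f^{-n}$ and $\sigma(a)=a$. In particular the Jacobian of $f$ is a root of unity.
\end{corollary}

Y.~Zhang~\cite{Z} proved the finiteness of $\Per(f,a)$ under additional hypotheses, for instance for dissipative families. We do not claim a converse to Corollary~\ref{cor1}. In particular, when $a$ is an isolated fixed point of such an involution, our arguments do not decide whether $\Per(f,a)$ is finite.

For a constant family the answer is complete.

\begin{corollary}\label{cor2}
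Let $f$ be an automorphism of $\C^2$ of H\'enon type and $C\subset\C^2$ an irreducible curve. The following are equivalent:
\begin{enumerate}
\item the curve $C$ contains infinitely many periodic points of $f$;
\item the curve $C$ is the set of fixed points of a polynomial involution $\sigma$ such that $\sigma\circ f^n\circ\sigma=f^{-n}$ for some $n\ge1$.
\end{enumerate}
If $f$ and $C$ are defined over $\Qbar$ and these conditions fail, then for some $\varepsilon>0$ only finitely many $z\in C(\Qbar)$ satisfy $\hat h^+_f(z)+\hat h^+_{f^{-1}}(z)\le\varepsilon$.
\end{corollary}

The implication (1)$\Rightarrow$(2) is the dynamical Manin--Mumford conjecture of Dujardin and Favre~\cite{DF}. They proved the reverse implication. They also deduced from (1) that all Galois conjugates of the Jacobian have modulus one, and that the Jacobian is a root of unity under a transversality assumption.

\begin{center}$\diamond$\end{center}

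Here is an outline of the proof of the Main Theorem. Let $u_a(t)$ and $u_b(t)$ be the forward Green functions evaluated at the marked points. As in~\cite{FG1}, at each puncture of $S$ we view $f$ as a map over a field of Laurent series. There is a puncture at which the orbit of $a$ escapes to infinity. Near it, $u_a$ is the logarithm of the modulus of a B\"ottcher coordinate.

Equidistribution shows that the measures $dd^c\max\{pu_a,qu_b\}$ are all proportional. This leaves two cases at our puncture. Either $b$ escapes too and $u_b$ is a multiple of $u_a$, or the logarithmic derivative of the B\"ottcher coordinate of $a$ is a rational function on $S$. So far we follow the strategy of~\cite{BD2,DF}, and the use of weighted maxima comes from~\cite{FG2}.

In one variable the B\"ottcher coordinate is invertible, so a relation between two such coordinates produces a candidate for the conjugacy. In the plane it is only one function of two variables. The key observation is that we need not produce a candidate. The relation places the orbit of $(a,b)$ on a formal \emph{hypersurface} at infinity in $\A^2\times\A^2$, and an auxiliary polynomial then shows that this orbit is not Zariski dense (\S\ref{sec:formal}). This construction is in the spirit of Xie's algebraization theorem~\cite{X}, which is used in~\cite{FG3}. Products of H\'enon maps have so few invariant subvarieties that the conjugacy follows (\S\ref{sec:inv}).

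It remains to exclude the second case, and to show that $f$ and $g$ have iterates of the same dynamical degree. For both we differentiate with respect to the parameter. We prove in \S\ref{sec:one} that the iterates of $a$ satisfy no common algebraic differential equation of first order, a statement reminiscent of~\cite{BB}. The same auxiliary construction would provide such an equation in either situation. The argument is completed in \S\ref{sec:two} and \S\ref{sec:equi}, and the corollaries are proved in \S\ref{sec:rev}.

\section{Invariant subvarieties}\label{sec:inv}

We call an automorphism \emph{normalized} if it has the form $f=h_k\circ\dots\circ h_1$ with
\[h_j(x,y)=(y,\,p_j(y)-\delta_jx),\]
where $\delta_j\ne0$ and $p_j$ is monic of degree $d_j\ge2$. Its dynamical degree is $d=d_1\cdots d_k$. By Friedland and Milnor~\cite{FM}, over an algebraically closed field of characteristic zero every automorphism of H\'enon type is conjugate to a normalized one.

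In this section $f$ and $g$ are normalized and defined over a field $L$ isomorphic to $\C$. Later $L$ will be the algebraic closure of $\C(S)$.

We shall use the following remarks without further mention. Let $F$ be an automorphism of $\A^N$, let $q$ be a point, and let $Z_k$ be the Zariski closure of $\{F^{kn}(q)\}_{n\ge0}$. We have $F^k(Z_k)\subset Z_k$, hence $F^k(Z_k)=Z_k$ by Noetherianity. Since $Z_1=\bigcup_{i<k}F^i(Z_k)$, a dense orbit remains dense along every arithmetic progression. Finally, if $k$ is chosen so that $Z_k$ is minimal, then $Z_k$ is irreducible. Indeed a component containing $q$ is invariant under some iterate, so it contains some $Z_{k'}$.

\subsection{Curves and coverings}
The absence of invariant curves is due to Bedford and Smillie~\cite{BS}. We need it in the following form.

\begin{lemma}\label{lem:curve}
For any curve $C\subset\A^2$, the degrees of the curves $f^n(C)$, $n\in\Z$, are unbounded. Consequently:
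\begin{enumerate}
\item a proper Zariski closed subset of $\A^2$ invariant under an iterate of $f$ is finite;
\item a polynomial $H$ such that $H\circ f=cH+c'$ with $c,c'\in L$ is constant;
\item if $G$ is an automorphism of $\A^N$, a hypersurface of $\A^2\times\A^N$ invariant under $f\times G$ has the form $\A^2\times V'$.
\end{enumerate}
\end{lemma}

\begin{proof}
A primitive parametrization of a branch of $C$ at infinity is a point $(x,y)\in L((\tau))^2$ of norm $>1$. If $|y|\ge|x|$, its image under $h_j$ satisfies the same inequality and has norm $|y|^{d_j}$. Thus $f^n(x,y)$ has a pole of order at least $d^n$, and $\deg f^n(C)\ge d^n$ for $n\ge0$. If $|x|>|y|$, we argue in the same way with $f^{-1}$.

Statement (1) follows, and (2) is obtained by considering a level curve of $H$. In (3), suppose the equation of the hypersurface $V$ involves the variables of $\A^2$. Then some fiber $V_\zeta\subset\A^2$ is a curve, and the curves $f^n(V_\zeta)=V_{G^n(\zeta)}$ have degree at most $\deg V$, a contradiction.
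\end{proof}

\begin{lemma}\label{lem:cover}
Let $F$ be an automorphism of an irreducible surface $V$, and $\pi:V\to\A^2$ a dominant morphism with $\pi\circ F=f\circ\pi$. Then $\pi$ is an isomorphism over the complement of a finite set.
\end{lemma}

\begin{proof}
The largest Zariski open subset of $\A^2$ over which $\pi$ is finite and \'etale is non-empty and $f$-invariant. Its complement is finite by Lemma~\ref{lem:curve}. The complement of a finite subset of $\C^2$ is simply connected and $V$ is irreducible, so the covering has degree one.
\end{proof}

\begin{proposition}\label{prop:graph}
Let $a,b\in L^2$ be non-periodic under $f$ and $g$ respectively. If the orbit of $(a,b)$ under $f\times g$ is not Zariski dense in $\A^4$, there exist $k\ge1$ and an automorphism $\sigma$ of $\A^2$ such that $\sigma\circ f^k=g^k\circ\sigma$ and $\sigma(a)=b$.
\end{proposition}

\begin{proof}
Choose $k$ so that the closure $V$ of the orbit under $f^k\times g^k$ is irreducible. By Lemma~\ref{lem:curve}(1), both projections $\pi_1,\pi_2:V\to\A^2$ are dominant. By Lemma~\ref{lem:curve}(3), $V$ is not a hypersurface. It is thus a surface. Lemma~\ref{lem:cover} shows that $\sigma:=\pi_2\circ\pi_1^{-1}$ is birational, and that $\sigma$ and $\sigma^{-1}$ are regular outside finite sets. Both are therefore polynomial, and $V$ is the graph of $\sigma$.
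\end{proof}

\subsection{Fields of directions}
The next statement is a variation on Brunella's theorem that H\'enon maps preserve no algebraic foliation~\cite{Br}. We write $z=(x,y)$ for a point of the plane, $\xi$ for a tangent vector, and $\lambda$ for an additional variable.

\begin{proposition}\label{prop:web}
There is no non-zero $Q\in L(z,\lambda)[\xi]$, homogeneous of positive degree in $\xi$, such that $Q(f(z),d\lambda;Df(z)\xi)=c\,Q(z,\lambda;\xi)$ with $c\in L(z,\lambda)$.
\end{proposition}

\begin{proof}
We may assume that the coefficients of $Q$ are coprime polynomials in $(z,\lambda)$. The left hand side then has the same property, since $f$ is an automorphism and $Df\in\mathrm{GL}_2(L[z])$. Hence $c$ is a constant. Replacing $Q$ by the coefficient of a suitable power of $\lambda$, we may assume that it does not depend on $\lambda$.

The set $\{Q=0\}\subset\A^2\times\p^1$ has a component dominating $\A^2$, which is invariant once $f$ is replaced by an iterate. By Lemma~\ref{lem:cover} this component is a rational field of lines. It is spanned by a polynomial vector field $Y$ with finitely many zeros, and $Df\cdot Y=c'\,Y\circ f$ for a constant $c'\ne0$. As the Jacobian of $f$ is constant, we get $\dv Y=c'(\dv Y)\circ f$. Thus $\dv Y$ is constant by Lemma~\ref{lem:curve}(2).

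If $\dv Y=0$, then $Y$ is the Hamiltonian field of a non-constant polynomial $H$, and $f^*dH$ is a constant multiple of $dH$. This contradicts Lemma~\ref{lem:curve}(2). Otherwise $c'=1$ and, identifying $L$ with $\C$, the map $f$ commutes with the local flow of $Y$. Since $f$ has infinitely many periodic points~\cite{BLS}, one of them is not a zero of $Y$. Its flow line consists of fixed points of a single iterate of $f$, which contradicts Lemma~\ref{lem:curve}(1).
\end{proof}

\section{The Green function near a puncture}\label{sec:green}

\subsection{Uniform estimates}
We recall the constructions of~\cite{HO}, keeping track of the constants. Let $f$ be normalized over a valued field, and let $\|\cdot\|$ be the sup norm. By the \emph{coefficients} of $f$ we mean the $\delta_j$ and the coefficients of the $p_j$. In the non-Archimedean case, let $R\ge1$ be the maximum of their absolute values and put $\epsilon=0$. In the Archimedean case, let $R$ be twice the sum of their absolute values and put $\epsilon=\log2$.

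The set $V^+:=\{|y|\ge|x|,\ |y|>R\}$ is mapped into itself by each $h_j$, and on this set
\[\bigl|\log|p_j(y)-\delta_jx|-d_j\log|y|\bigr|\le\epsilon.\]
Moreover $\log\max\{\|h_j(z)\|,R\}\le d_j\log\max\{\|z\|,R\}+\epsilon$ for all $z$.

Let $z_i=(x_i,y_i)$ be the successive images of $z=z_0$ under $h_1,h_2,\dots$, the indices being read cyclically. We have $x_{i+1}=y_i$, and $|y_i|\le\max\{|x_i|,R\}$ as long as $z_i\notin V^+$. Hence $\|z_i\|\le\max\{\|z\|,R\}$ until the orbit enters $V^+$. It follows that the Green function $G_f:=\lim d^{-n}\log^+\|f^n\|$ exists, that $G_f\le\log\max\{\|\cdot\|,R\}+\epsilon$, and that $|G_f-\log|y||\le\epsilon$ on $V^+$. Distinguishing whether or not $f^n(z)$ lies in $V^+$, we obtain
\begin{equation}\label{eq:basic}
\Bigl|G_f(z)-\frac1{d^n}\log^+\|f^n(z)\|\Bigr|\le\frac1{d^n}\bigl(\log\max\{\|z\|,R\}+\epsilon\bigr)
\end{equation}
for all $z$ and all $n\ge0$.

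\subsection{The B\"ottcher coordinate}
Let $A$ be a $\Q$-algebra containing the coefficients of $f$. In the coordinates $s=x/y$ and $r=1/y$ we have
\[h_j(s,r)=\Bigl(\frac{r^{d_j-1}}{\theta_j},\frac{r^{d_j}}{\theta_j}\Bigr),\qquad\theta_j:=\frac{p_j(y)-\delta_jx}{y^{d_j}}\in1+rA[s,r].\]
The product
\[E:=\prod_{i\ge1}\theta_i(z_{i-1})^{1/(d_1\cdots d_i)}\]
converges in $1+rA[s][[r]]$, and $\varphi_f:=E/r$ satisfies $\varphi_f\circ f=\varphi_f^d$. Over $\C$ the product also converges on $\{|s|<1,\ |r|<1/R\}$. There we have $\frac12\le|E|\le2$ and $G_f=\log|\varphi_f|$.

\subsection{Escaping points}\label{sec:escape}
In proving the Main Theorem we may replace $S$ by a finite cover and conjugate each pair. Indeed the orbit of $a$ under $f^n$ is Zariski dense by Lemma~\ref{lem:curve}. An automorphism $\sigma$ as in the conclusion is therefore determined by $n$ and $m$, and it descends to $\C(S)$ by Galois theory. Moreover a conjugacy changes $\hat h^+$ at most by a factor depending on its degree.

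From now on, $S$ is smooth and affine, $f$ and $g$ are normalized of dynamical degrees $d$ and $\tilde d$, and their coefficients, the $\delta_j^{-1}$ and the coordinates of $a$ and $b$ are regular on $S$. We set $K:=\C(S)$ and
\[a_n:=f^n(a),\qquad u_a(t):=G_{f_t}(a(t)),\]
and we define $b_n$ and $u_b$ likewise. By~\eqref{eq:basic}, $u_a$ is continuous and subharmonic, and $u_a(t)=0$ if and only if the sequence $a_n(t)$ is bounded. Where it is positive, $u_a$ is locally equal to $d^{-n}\log|\varphi_f(a_n)|$ for large $n$, hence harmonic.

A \emph{puncture} is a point $\gamma$ of the smooth compactification of $S$ which is not in $S$. When working near $\gamma$, we denote by $t\in K$ a local coordinate at $\gamma$, by a prime the derivative with respect to $t$, and by $\ord$ the order at $\gamma$. We say that $a$ \emph{escapes} at $\gamma$ if its orbit enters $V^+$ over the valued field $\C((t))$.

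Estimate~\eqref{eq:basic} gives $u_a=O(\log|t|^{-1})$ at every puncture. It also shows that the coordinates of $a_n$ are rational functions of degree $O(d^n)$. If $a$ does not escape at $\gamma$, the $a_n$ have poles of bounded order there, and~\eqref{eq:basic} yields
\begin{equation}\label{eq:noescape}
u_a=o(\log|t|^{-1}).
\end{equation}

Suppose that $a$ escapes at $\gamma$, and let $(s_n,r_n)$ be the coordinates of $a_n$. There is a rational number $\ell_a>0$ such that for large $n$
\begin{equation}\label{eq:ord}
\ord r_n=\ell_ad^n\quad\text{and}\quad\ord s_n\ge\tfrac12\ell_ad^n.
\end{equation}
Fix such an $n$, so large that $|s_n|\le\frac12$ and $|r_n|R\le|t|$ for small $t$. By Cauchy's estimates, the terms of degree at least $J$ in $r$ contribute $O(|t|^J)$ to $E(s_n,r_n)$. Thus $\varphi_f(a_n)$ is meromorphic at $\gamma$, and its Laurent expansion is obtained by formal substitution. In particular $u_a$ is positive and harmonic in a punctured neighborhood of $\gamma$, with $u_a=\ell_a\log|t|^{-1}+O(1)$. The meromorphic germ
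\[\omega_a:=2\frac{\partial u_a}{\partial t}=\frac1{d^n}\frac{\varphi_f(a_n)'}{\varphi_f(a_n)}\]
has a simple pole of residue $-\ell_a$.

\begin{lemma}\label{lem:active}
Under either assumption of the Main Theorem, $a$ escapes at some puncture, and so does $b$.
\end{lemma}

\begin{proof}
Suppose that $a$ escapes nowhere. The coordinates of all $a_n$ then lie in the space $W$ of regular functions on $S$ whose poles are bounded by a fixed divisor. Choose $M$ larger than the degree of this divisor. An element of $W$ is determined by its values at any $M$ distinct points. If $\Per(f,a)$ is infinite, a common period $N$ for $M$ of its elements gives $a_N=a$, a contradiction.

Under assumption (2), evaluation at any $t\in S(\Qbar)$ is, on $W$, a $\Qbar$-linear combination of the evaluations at any $M$ distinct points $t_1,\dots,t_M\in S(\Qbar)$. Hence $\hat h^+_{f_t}(a(t))\le\sum_j\hat h^+_{f_{t_j}}(a(t_j))$, and the right hand side can be made arbitrarily small. Summing~\eqref{eq:basic} over all places, we see that the orbit of $a(t)$ has bounded height, so it is finite. Thus $\Per(f,a)$ is infinite and we conclude as before.
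\end{proof}

\section{Formal relations along an orbit}\label{sec:formal}

Fix a puncture $\gamma$. We say that a series $\Phi=\sum_I\Phi_I(\lambda)w^I\in K[\lambda][[w_1,\dots,w_N]]$ is \emph{moderate} if, for some constant $C$, all coefficients of $\Phi_I$ have order at least $-C(1+|I|)$ at $\gamma$. Moderate series form a ring. It is stable under the derivations $\partial/\partial w_j$, and under the derivation $\partial$ which differentiates the coefficients with respect to $t$. Such a series can be evaluated at $\lambda\in\C$ and $w\in\C((t))^N$ as soon as the coordinates of $w$ have order larger than $C$.

The series $E$ and $1/E$ are moderate. Indeed, if the coefficients of $f$ have poles of order at most $C$, then in the coordinates $(s,t^{-C}r)$ the series $\theta_j$ and $h_j$ have coefficients regular at $\gamma$, and so do $E$ and $1/E$.

\begin{proposition}\label{prop:siegel}
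Let $\lambda_i\in\C$ and $w_i\in K^N$ be two sequences, and let $H_i\to\infty$. Suppose that the coordinates of $w_i$ have degree $O(H_i)$ and vanish at $\gamma$ to order at least $H_i$. Suppose that $\Phi(\lambda_i,w_i)=0$ for all large $i$, where $\Phi$ is a non-zero moderate series.

Then there is a non-zero polynomial $P\in K[\lambda,w]$ such that $P(\lambda_i,w_i)=0$ for all large $i$. If $\Phi$ does not depend on $\lambda$, one can choose $P\in K[w]$.
\end{proposition}

\begin{proof}
Choose an integer $c$ such that the degrees of the coordinates of $w_i$ have sum at most $cH_i$. Let $\mathfrak m$ be the maximal ideal of $K(\lambda)[[w]]$, and $e$ the order of $\Phi$. For $M>e$ the quotient by the ideal $(\Phi)+\mathfrak m^M$ has dimension
\[\binom{M+N-1}{N}-\binom{M-e+N-1}{N}=O(M^{N-1})\]
over $K(\lambda)$. Polynomials of degree at most $D$ form a space of dimension at least $D^N/N!$. Set $M=(c+1)D$ and take $D$ large. We find polynomials $P\ne0$ and $Q$ in $w$ such that $\deg_wP\le D$ and $P-Q\Phi\in\mathfrak m^M$. After clearing denominators, their coefficients lie in $K[\lambda]$. If $\Phi$ does not depend on $\lambda$, we work over $K$ instead.

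The series $P-Q\Phi$ is moderate. Hence for large $i$
\[\ord P(\lambda_i,w_i)=\ord\,(P-Q\Phi)(\lambda_i,w_i)\ge(c+1)DH_i-O(1).\]
On the other hand $\lambda_i$ is a constant, so the rational function $P(\lambda_i,w_i)$ has at most $cDH_i+O(1)$ poles. It therefore vanishes for large $i$.
\end{proof}

When $a$ escapes at $\gamma$, by~\eqref{eq:ord} the functions $s_n,r_n,s'_n,r'_n$ satisfy the hypotheses on degrees and orders with $H_n=\ell_ad^n/3$. They are related to $(a_n,a'_n)$ by a birational change of variables, which does not affect Zariski density. We introduce the moderate series in four variables
\[\Theta_f(s,r,\dot s,\dot r):=-\dot r+\frac rE\Bigl(\partial E+\dot s\,\frac{\partial E}{\partial s}+\dot r\,\frac{\partial E}{\partial r}\Bigr).\]
Taking the logarithmic derivative of $\varphi_f(a_n)=E(s_n,r_n)/r_n$, we get for large $n$
\begin{equation}\label{eq:theta}
\Theta_f(s_n,r_n,s'_n,r'_n)=d^n\,\omega_a\,r_n.
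\end{equation}

\section{The point $a$ escapes}\label{sec:one}

In this section we assume that $a$ escapes at the puncture $\gamma$. Zariski closures are taken over $\bar K$.

\begin{proposition}\label{prop:jets}
The sequence $(a_n,a'_n,d^n)$ is Zariski dense in $\A^5$.
\end{proposition}

\begin{proof}
This sequence is an orbit of the automorphism
\[F(z,\xi,\lambda):=\bigl(f(z),\ Df(z)\xi+\partial f(z),\ d\lambda\bigr).\]
Replacing $f$ by an iterate, we may assume that its closure $V$ is irreducible. Let $V_0$ be the closure of the image of $V$ in the space $\A^3$ with coordinates $(z,\lambda)$. It dominates the $z$-plane by Lemma~\ref{lem:curve}(1), and it dominates the $\lambda$-line. Lemma~\ref{lem:curve}(3) thus gives $V_0=\A^3$.

Suppose that $V\ne\A^5$. The geometric generic fiber of $V\to\A^3$ is then a curve or a finite set in the $\xi$-plane. If it is a curve, consider its directions at infinity. If it is finite with at least two points, consider the directions of the lines joining two of them. In both cases we get a finite non-empty set of directions, which is the zero set of a form $Q\in\bar K(z,\lambda)[\xi]$. Since $F$ acts on fibers by affine maps with linear part $Df$, this contradicts Proposition~\ref{prop:web}.

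Hence $V$ is the closure of the graph of a rational map $\xi=Y(z,\lambda)$ such that
\[Y(f(z),d\lambda)=Df(z)\,Y(z,\lambda)+\partial f(z).\]
If $\partial Y/\partial\lambda$ were non-zero, its direction would again contradict Proposition~\ref{prop:web}. So $Y$ depends only on $z$. Its polar curve is $f$-invariant, hence empty, and $Y$ is polynomial. Its coefficients lie in $K$ because $V$ is the closure of a set of $K$-points. We conclude that
\[a'_n=Y(a_n)\quad\text{for all }n\ge0.\]

Let $S'\subset S$ be the complement of a finite set, chosen so that $t$ is a local coordinate at each point of $S'$ and the coefficients of $Y$ are regular on $S'$. If $u_a$ vanishes at a point of $S'$, the values of the $a_n$ at this point are bounded. By Cauchy's theorem on differential equations, the $a_n$ are then uniformly bounded on a neighborhood, on which $u_a$ vanishes. So $\{u_a=0\}$ is open and closed in $S'$, and $u_a$ is either zero or a positive harmonic function on $S'$. A non-negative harmonic function on an algebraic curve is constant, whereas $u_a$ is unbounded near $\gamma$. This is a contradiction.
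\end{proof}

\begin{corollary}\label{cor:omega}
The germ $\omega_a$ does not belong to $K$.
\end{corollary}

\begin{proof}
Otherwise $\Theta_f-\lambda\omega_ar$ is a non-zero moderate series. By~\eqref{eq:theta}, Proposition~\ref{prop:siegel} applies to it with $\lambda_n=d^n$, and this contradicts Proposition~\ref{prop:jets}.
\end{proof}

\section{The points $a$ and $b$ escape at the same puncture}\label{sec:two}

\begin{theorem}\label{thm:rigid}
Suppose that $a$ and $b$ both escape at $\gamma$, and that $u_a=c\,u_b$ near $\gamma$ for some constant $c$. Then there exist $n,m\ge1$ and an automorphism $\sigma$ of $\A^2$ over $\bar K$ such that $\sigma\circ f^n=g^m\circ\sigma$ and $\sigma(a)=b$.
\end{theorem}

We have $\omega_a=c\,\omega_b$, and $c=\ell_a/\ell_b$ is a positive rational number. Objects attached to $(g,b)$ carry a tilde.

\medskip

\noindent\textbf{Step 1}: the degrees $d$ and $\tilde d$ have a common power.

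\smallskip

Suppose that they do not. For $n,m\ge0$ and $j\ge1$ set
\[q_{n,m}:=\bigl(a_n,a'_n,b_m,b'_m,d^n/\tilde d^{\,m}\bigr)\in\A^9,\qquad\Sigma_j:=\bigl\{(n,m)\in\N^2,\ \tilde d^{\,-j}\le d^n/\tilde d^{\,m}\le\tilde d^{\,j}\bigr\}.\]
Let $Z_j$ be the Zariski closure of the set of points $q_{n,m}$ with $(n,m)\in\Sigma_j$. By~\eqref{eq:theta}, the non-zero moderate series $\tilde r\,\Theta_f-c\lambda r\,\Theta_g$ vanishes at $q_{n,m}$ when $n$ and $m$ are large. Along $\Sigma_j$ the numbers $d^n$ and $\tilde d^{\,m}$ are comparable. Proposition~\ref{prop:siegel} thus applies with $H_{n,m}=\frac13\min\{\ell_ad^n,\ell_b\tilde d^{\,m}\}$, and $Z_j\ne\A^9$ for all $j$.

The automorphisms $F$ attached to $f$ and $g$ in the proof of Proposition~\ref{prop:jets}, with $\lambda$ inverted for the second one, define an action of $\Z^2$ on $\A^9$ such that $(n',m')\cdot q_{n,m}=q_{n+n',m+m'}$. Among all irreducible components of all the $Z_j$, choose one of maximal dimension, say $V\subset Z_j$. For each $\nu\in\Sigma_1$, the translate $\nu\cdot V$ is contained in $Z_{j+1}$, so it is one of its components. Therefore $\Sigma_1$ is covered by finitely many cosets of the stabilizer of $V$.

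The set $\Sigma_1$ is infinite. It meets each coset of a cyclic subgroup in a finite set, because the linear form $n\log d-m\log\tilde d$ is injective on $\Z^2$. The stabilizer thus contains $k\Z^2$ for some $k\ge1$, and $V$ contains all the points $q_{n+kn',m+km'}$, $n',m'\ge0$, for some $(n,m)$. Applying Proposition~\ref{prop:jets} first to $(f,a)$ with $m'$ fixed, and then to $(g,b)$, we get $V=\A^9$. This is a contradiction.

\medskip

Replacing $f$ and $g$ by iterates, we now assume that $d=\tilde d$.

\medskip

\noindent\textbf{Step 2}: the sequence $(a_n,b_n)$ is not Zariski dense in $\A^4$.

\smallskip

Write $c=q/p$ with $p,q\ge1$, so that $p\,\omega_a=q\,\omega_b$. For large $n$ the quotient
\[\kappa_n:=\varphi_f(a_n)^p/\varphi_g(b_n)^q\]
is a non-zero constant, and $\kappa_{n+1}=\kappa_n^d$. In other words, the non-zero moderate series
\[\Phi:=\tilde r^{\,q}E^p-\lambda\,r^p\tilde E^q\]
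vanishes at $(a_n,b_n,\kappa_n)$. If the $\kappa_n$ are roots of unity, we can replace $p$ and $q$ by multiples so that $\kappa_n=1$. The claim then follows from Proposition~\ref{prop:siegel} applied to $\Phi|_{\lambda=1}$.

Otherwise the $\kappa_n$ are pairwise distinct. The points $(a_n,b_n,\kappa_n)$ form an orbit of the finite map $T(z,\tilde z,\lambda):=(f(z),g(\tilde z),\lambda^d)$. Let $Z\subset\A^5$ be the closure of a tail of this orbit, chosen minimal so that $T(Z)=Z$. Proposition~\ref{prop:siegel} gives $Z\ne\A^5$. If $(a_n,b_n)$ were dense, $Z$ would have a component $V$ of dimension $4$, and $T^k(V)=V$ for some $k\ge1$.

This hypersurface contains infinitely many points of the orbit, so its equation does not depend on $\lambda$ alone. All but finitely many of its fibers $V_\lambda$ are thus hypersurfaces of $\A^4$. Choose such a $\lambda$ which is a root of unity of order prime to $d$. Then $V_\lambda$ is invariant under an iterate of $f\times g$. This is impossible by Lemma~\ref{lem:curve}(3), applied to each of the two factors.

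\medskip

The points $a$ and $b$ are not periodic since they escape, and Theorem~\ref{thm:rigid} now follows from Proposition~\ref{prop:graph}.\qed

\section{Equidistribution of periodic parameters}\label{sec:equi}

In this section we prove the Main Theorem. We first state the equidistribution theorem that we use.

Let $X$ be a smooth and geometrically irreducible affine variety of dimension $N$ over a number field $\KK\subset\C$ containing $\sqrt{-1}$. Fix a closed embedding $\iota$ of $X$ into an affine space. For each place $v$, set $\epsilon_v=1$ if $v$ is Archimedean and $\epsilon_v=0$ otherwise. We say that a family of functions $\psi_v:X(\bar\KK_v)\to\mathbb R_+$ is \emph{nef} if there exist integers $e_n\ge1$, real numbers $\eta_n\to0$, and tuples $A_n$ of polynomials in $\iota$ with integer coefficients, such that
\[\Bigl|\psi_v-\frac1{e_n}\log^+\|A_n\|_v\Bigr|\le\eta_n\bigl(\log^+\|\iota\|_v+\epsilon_v\bigr)\]
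for all $v$ and $n$. Nef families are stable under sums and maxima. Summing over places and averaging over Galois conjugates as usual, we get a height $h_\psi$ on $X(\Qbar)$. We write $\psi$ for the continuous plurisubharmonic function on $X(\C)$ given by the place $\KK\subset\C$.

Such a family is a limit of nef model divisors in the boundary topology, so it defines a nef adelic line bundle in the sense of Yuan and Zhang. Its geometric volume is at least the mass of $(dd^c\psi)^N$. Their fundamental inequality and equidistribution theorem~\cite[Theorems 5.3.3 and 5.4.3]{YZ} give the following statement; see also~\cite{G}.

\begin{theorem}[Yuan--Zhang]\label{thm:YZ}
Let $(\psi_v)$ be nef with $(dd^c\psi)^N\ne0$. Let $(x_i)$ be a sequence in $X(\Qbar)$ which eventually leaves every proper subvariety, and such that $h_\psi(x_i)\to0$. Then the probability measures equidistributed on the Galois orbits of the $x_i$ converge weakly on $X(\C)$ to a positive multiple of $(dd^c\psi)^N$.
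\end{theorem}

For $(p,q)\in\N^2\setminus\{0\}$, set $u_{p,q}:=\max\{pu_a,qu_b\}$. By Lemma~\ref{lem:active} this non-negative function is unbounded on $S$. It is therefore not harmonic, and $dd^cu_{p,q}\ne0$.

\medskip

\noindent\textbf{Step 1}: construction of a sequence of small points.

\smallskip

To handle transcendental coefficients we use an auxiliary height on a base, in the manner of Moriwaki~\cite{M}. Our data are defined over a finitely generated subfield $\Qbar(B)\subset\C$, where $B$ is a smooth affine variety of dimension $m\ge0$. Under assumption (2) we take $B$ to be a point. Shrinking $B$, we obtain an \'etale map $\tau:B\to\A^m$ and a smooth affine family of irreducible curves $\pi:X\to B$ with generic fiber $S$, over which $f,g,a,b$ are defined. All of this is defined over some number field $\KK$. We include among the coordinates of $\iota$ the coefficients of $f$ and $g$, and the coordinates of $a$, $b$ and $\tau\circ\pi$.

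By~\eqref{eq:basic}, the Green functions at all places evaluated at $a$ form a nef family on $X$, whose height is $x\mapsto\hat h^+_{f_x}(a(x))$. The same holds for $b$. We keep the notation $u_a$, $u_b$, $u_{p,q}$ on $X(\C)$. For each $k\ge1$, the function
\[\psi_{p,q,k}:=u_{p,q}+k\,\rho\circ\pi,\qquad\rho:=\log^+\|\tau\|,\]
is thus part of a nef family.

Under assumption (1), each point of $\Per(f,a)\cap\Per(g,b)$ is algebraic over $\Qbar(B)$, since $a$ is not periodic. The Zariski closures over $\Qbar$ of these points give infinitely many hypersurfaces of $X$ dominating $B$, along which $a$ and $b$ are periodic. In each of them, the points at which the coordinates of $\tau\circ\pi$ are roots of unity are Zariski dense. We can therefore choose a sequence $(x_i)$ of such points which eventually leaves every proper subvariety of $X$. Under assumption (2) we take the given sequence. In both cases the height of $x_i$ tends to $0$ for each of the families $\psi_{p,q,k}$.

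\medskip

\noindent\textbf{Step 2}: we may assume that on $S$ the measures $dd^cu_{p,q}$ are all proportional.

\smallskip

The measure $\nu:=(dd^c\rho)^m$ is the pull-back by $\tau$ of the Haar measure of the unit torus. It is non-zero and gives no mass to proper subvarieties. So $\nu$-almost every $\beta\in B(\C)$ defines an embedding of $\Qbar(B)$ in $\C$. For such $\beta$, the fiber $S_\beta$ and its two pairs are the images of the original data under a field automorphism of $\C$. The assumptions and the conclusion of the Main Theorem are invariant under this automorphism, so we are free to replace $S$ by $S_\beta$. The slicing formula for continuous potentials gives
\[\mu_{p,q}:=dd^cu_{p,q}\wedge\pi^*(dd^c\rho)^m=\int dd^c\bigl(u_{p,q}|_{S_\beta}\bigr)\,d\nu(\beta)\ne0.\]

Since $(dd^c\rho)^{m+1}=0$, the measure $(dd^c\psi_{p,q,k})^{m+1}$ is a polynomial in $k$ of degree $m$, whose coefficients are positive measures and whose leading coefficient is $(m+1)\mu_{p,q}$. It is thus non-zero. By Theorem~\ref{thm:YZ}, it is a multiple of the limit distribution of the Galois orbits of the $x_i$, which does not depend on $p$, $q$ or $k$. By interpolation in $k$ the same holds for the leading coefficient, so all the measures $\mu_{p,q}$ are proportional. By uniqueness of disintegration, the countably many measures $dd^c(u_{p,q}|_{S_\beta})$ are proportional for $\nu$-almost every $\beta$.

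\medskip

\noindent{\bf Step 3}: if $a$ escapes at $\gamma$, then $u_b/u_a$ is constant near $\gamma$.

\smallskip

Let $\Delta^*$ be a punctured disk centered at $\gamma$ on which $u_a$ is positive and harmonic. By Step 2, all the functions $u_{p,q}$ are harmonic on $\Delta^*$. For $p,q\ge1$ the function
\[u_{p,q}-pu_a=\max\{0,\,qu_b-pu_a\}\]
is therefore harmonic and non-negative, so it is either identically zero or everywhere positive. Thus on $\Delta^*$ either $u_b/u_a\le p/q$ everywhere, or $u_b/u_a>p/q$ everywhere. As $p/q$ is arbitrary, $u_b/u_a$ is constant.

\medskip

\noindent\textbf{Step 4}: conclusion.

\smallskip

By Lemma~\ref{lem:active} there is a puncture $\gamma$ at which $a$ escapes. Suppose that $b$ does not escape at $\gamma$. Then $u_b=0$ near $\gamma$, by Step 3 and~\eqref{eq:noescape}. By Step 2, the function $h:=u_a-\alpha u_b$ is harmonic on $S$ for some $\alpha>0$. It has at most logarithmic growth at each puncture, so the holomorphic form $\partial h$ extends meromorphically to the compactification of $S$. Near $\gamma$ we have $h=u_a$, whence $\omega_a=2\,\partial h/\partial t$ belongs to $K$. This contradicts Corollary~\ref{cor:omega}.

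So $b$ escapes at $\gamma$ as well, and by Step 3 the functions $u_a$ and $u_b$ are proportional near $\gamma$. Theorem~\ref{thm:rigid} provides the conjugacy, which is defined over $\C(S)$ as explained in \S\ref{sec:escape}. This proves the Main Theorem.\qed

\section{Reversible automorphisms}\label{sec:rev}

\begin{proof}[Proof of Corollary~\ref{cor1}]
The Main Theorem applied to $(f,a)$ and $(f^{-1},a)$ gives $\sigma$ such that $\sigma\circ f^n=f^{-m}\circ\sigma$ and $\sigma(a)=a$. Since $f$ and $f^{-1}$ have the same dynamical degree, $n=m$. The automorphism $\sigma^2$ commutes with $f^n$ and fixes $a$. It thus fixes every point of the orbit of $a$ under $f^n$, which is Zariski dense by Lemma~\ref{lem:curve}. Hence $\sigma^2=\mathrm{id}$. Taking Jacobians, we get $\mathrm{Jac}(f)^{2n}=1$.
\end{proof}

The same proof applies under assumption (2) of the Main Theorem for the pairs $(f,a)$ and $(f^{-1},a)$.

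\begin{proof}[Proof of Corollary~\ref{cor2}]
The implication (2)$\Rightarrow$(1) is proved in~\cite{DF}. Assume that (1) holds, or that $f$ and $C$ are defined over $\Qbar$ and that no $\varepsilon$ as in the statement exists. We must prove (2).

Take $S=C$, with the constant family $f$ and the tautological point $a(t)=t$. This pair is not periodic by Lemma~\ref{lem:curve}. We obtain $n\ge1$ and an algebraic family of involutions $\sigma_t$, parameterized by a Zariski open subset of $C$, such that $\sigma_t\circ f^n\circ\sigma_t=f^{-n}$ and $\sigma_t(t)=t$.

For each $j\ge1$, the map $\sigma_t$ preserves the finite set of fixed points of $f^{nj}$. Hence $\sigma_t(z)$ does not depend on $t$ when $z$ is periodic. Periodic points form an infinite invariant set, so they are Zariski dense, and $\sigma_t=\sigma$ is constant. It fixes $C$ pointwise and is not the identity. A polynomial involution of the plane is conjugate to a linear one~\cite{Kam}. Its set of fixed points is therefore irreducible, and so equal to $C$.
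\end{proof}

\end{document}
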